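# Entropy Games and Bernoulli Convolutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Bernoulli convolution with base $q\in(1,2)$ is the law of $\sum d_iq^{-i}$ for independent fair binary digits $d_i$. We determine its $L^p$-spectrum for negative $p$ whenever $q$ is exponentially separated. This covers all rational bases, and all bases outside a set of dimension zero. Together with a theorem of Shmerkin, it gives the whole spectrum, which consists of two linear pieces. For such bases below the golden ratio, every interior point of the support has local dimension one and has a normal expansion. The proof treats the counting of expansions as an entropy game and improves its payoff by local changes.

## 1 Introduction

For $1<q<2$, a number usually has many expansions $x=\sum_{i\ge1}d_iq^{-i}$ with digits $0$ and $1$. Let $N_n(x)$ count their prefixes of length $n$. Its average over $x$ is $(2/q)^n$, and its fluctuations describe the fine structure of the Bernoulli convolution $\nu$. The multifractal problem asks for the size of these fluctuations. It is summarized by the $L^p$-spectrum $\tau(p)$, in which positive $p$ detect points with many expansions and negative $p$ detect points with few.

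The first half of the problem is settled for exponentially separated bases. Hochman [9] proved that $\nu$ then has dimension one, and Shmerkin [16] proved that no point has exponentially more prefixes than the average. This gives $\tau(p)=p-1$ for $p\ge0$. For general self-similar measures and $0<p<1$, see Barral and Feng [3].

Less is known about lower bounds. Below the golden ratio $\varphi$, every interior point has uncountably many expansions [5]. Feng and Sidorov [7] showed that its prefixes grow exponentially. They also showed that for Pisot bases the typical growth rate is less than $2/q$. Kempton [12] obtained the typical rate when $\nu$ is absolutely continuous. For almost every $q<\sqrt2$ the density is continuous and positive inside the support [14, 17], which settles those bases. Jordan, Shmerkin and Solomyak [11] studied the multifractal problem for typical bases and found exceptional local dimensions arising from unique expansions. To our knowledge, the negative half of the spectrum has remained open both for typical $q>\sqrt2$ and for general rational $q$.

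We prove that for every exponentially separated $q\in(1,2)$ and every real $p$,
$$\tau(p)=\min\Big\{p-1,\ \frac{p}{\log_2q}-\dim_HU_q\Big\},$$
where $U_q$ is the set of numbers with a unique expansion (Theorem 14). If moreover $q<\varphi$, then $N_n(x)^{1/n}\to2/q$ at **every** interior point (Theorem 15). The threshold $\varphi$ is sharp.

We borrow the language of the entropy games of Asarin, Cervelle, Degorre, Dima, Horn and Kozyakin [1]. In such a game Despot tries to limit the growth of the set of behaviors of a non-deterministic People. Choices at different positions are independent, so one-round inequalities can be checked row by row and then multiplied. The hourglass argument of [1] improves a single row and deduces a strict improvement of the growth rate. That deduction uses positivity of the matrices, which ensures that the improved row is visited.

In our game Despot reveals $x$ and People chooses its digits. Positions are real numbers, and positivity is not available. A similar role is played by an *escape theorem*: if People has positive entropy, it cannot be confined to a small set of positions, with constants independent of the length of a round. The proof uses Hochman's inverse theorem and adapts his comparison of entropies at two scales [9]. A related dimension result for dependent digits is due to Jordan and Rapaport [10]. Choosing digits at random goes back to Dajani and Kraaikamp [4].

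Section 2 fixes notation and states the results we quote. Section 3 defines the game, and Section 4 proves the escape theorem. Section 5 derives the main results. Section 6 treats finite entropy games and normal expansions, and Section 7 lists remaining questions. Lemmas are proved in the Appendix.

## 2 Preliminaries

### 2.1 Expansions and Bernoulli Convolutions

Fix $q\in(1,2)$. Logarithms are in base $2$, and $|X|$ denotes Lebesgue measure. Put
$$R=\frac1{q-1},\qquad I=[0,R],\qquad\Lambda=\log(2/q).$$
For a binary word $w=d_1\dots d_n$, let $P_w=\sum d_iq^{n-i}$ and $T_wx=q^nx-P_w$. We say that $w$ *leads* $x$ to $T_wx$. Then $N_n(x)$ is the number of words of length $n$ that lead $x$ into $I$.

The measure $\nu$ has support $I$. It is the average of its $2^n$ affine copies on the *cylinders* $T_w^{-1}I$, each of length $Rq^{-n}$. Hence, for closed balls,
$$\nu\big(B(x,Rq^{-n})\big)\ge2^{-n}N_n(x).\tag{1}$$

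Let $\Sigma_p(\rho)$ be the supremum of $\sum_j\nu(B(x_j,\rho))^p$ over families of disjoint balls centered in $I$. The *$L^p$-spectrum* is
$$\tau(p)=\lim_{\rho\to0}\frac{\log\Sigma_p(\rho)}{\log\rho}.$$

We call $q$ *(exponentially) separated* if there is an integer $D\ge1$ such that, for infinitely many $n$,
$$|P_w-P_{w'}|\ge2^{-Dn}\quad\text{for all distinct }w,w'\in\{0,1\}^n.\tag{2}$$
Padding with zeros gives the same bound for distinct shorter words of equal length. An algebraic $q$ is separated unless it is a root of a non-zero polynomial with coefficients $0,\pm1$. In particular every rational $q$ is separated. The bases that are not separated form a set of Hausdorff dimension zero [9].

### 2.2 The Core and Forced Words

Both digits lead $x$ into $(0,R)$ exactly when $x$ lies in the *switch interval* $S=(1/q,R/q)$. This interval contains $R/2$. The *midpoint rule* uses the digit $0$ when $x\le R/2$ and the digit $1$ otherwise. Define the *core* $K_0$ and a neighborhood $K\subset(0,R)$ by
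$$K_0=\Big[\frac{R-1}2,\frac{R+1}2\Big],\qquad r=\min\Big\{1,\frac{R-1}4\Big\},\qquad K=K_0+[-r,r].$$
Let $M_n(x)\le N_n(x)$ count the words of length $n$ that lead $x$ into $K_0$, and put $f_n=\log M_n$.

**Lemma 1.**

1. *The midpoint rule preserves $K_0$ and brings any compact subset of $(0,R)$ into $K_0$ in bounded time. Thus $M_n(x)$ is non-decreasing in $n$, and we can fix $k$ with $M_k\ge1$ on $K$.*
2. *If $|x-y|\le rq^{-n}$, then $M_{n+k}(x)\ge M_n(y)$.*
3. *Every subinterval of $(0,R)$ contains an interval on which $M_n\ge2$ for all large $n$.*

A word of length $n$ is *forced* if the midpoint rule produces it from a point of $I$ whose positions at times $0,\dots,n-1$ avoid $S$. The number $u_n\ge1$ of forced words is submultiplicative, so $h=\lim\frac1n\log u_n$ exists. The next lemma is a form of a known dimension formula [13].

**Lemma 2.** $\dim_HU_q=h/\log q$.

Points with very few expansions must follow forced words most of the time.

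**Lemma 3.** *For every $\varepsilon>0$ there is $\eta>0$ such that, for large $n$,*
$$\big|\{x\in K_0:f_n(x)\le\eta n\}\big|\le2^{(h+\varepsilon)n}q^{-n}.$$
*If $q<\varphi$, this set is empty for some $\eta>0$ and all large $n$.*

### 2.3 Entropy of a Measure

A *cell of level $j$* is a half-open dyadic interval of length $2^{-j}$. Write $H_j(\mu)$ for the Shannon entropy of $\mu$ on these cells, and $\mu|C$ for $\mu$ conditioned on $C$. We use three standard facts.

- $H_j$ is concave, and $0\le H_{j+1}-H_j\le1$.
- An affine map whose slope is bounded above and below changes $H_j$ by $O(1)$. Consequently $H_j(\mu*\zeta)\ge H_j(\mu)-O(1)$.
- Suppose the pairs $(U,V)$ and $(U',V')$ agree with probability at least $1-\varepsilon$, and $U'$ takes at most $A$ values. Conditioning on the event of agreement gives
$$H(U'\mid V')\le H(U\mid V)+1+\varepsilon\log A.\tag{3}$$

We rely on the following two theorems.

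**Theorem 4** (Shmerkin [16, Theorem 6.2 and Lemma 1.7]). *Let $q$ be separated. Draw digits in independent, identically distributed blocks of length $\ell$, each block having probability at most $q^{-\ell}$. For every $\varepsilon>0$, the law of $\sum d_iq^{-i}$ gives mass $O(\rho^{1-\varepsilon})$ to all intervals of length $\rho$. In particular this holds for $\nu$.*

**Theorem 5** (Hochman [9, Theorem 2.7]). *For every $\varepsilon>0$ and integer $a\ge1$ there is $\xi>0$ with the following property for large $n$. Let $\mu,\zeta$ be probability measures on $[0,1]$ with $H_n(\mu*\zeta)<H_n(\mu)+\xi n$. Then all but $\varepsilon n$ of the levels $j\in\{1,\dots,n\}$ are of one of two types:*

1. *the cells $C$ of level $j$ with $H_{j+a}(\mu|C)>(1-\varepsilon)a$ have total $\mu$-mass above $1-\varepsilon$;*
2. *the cells $C$ of level $j$ with $H_{j+a}(\zeta|C)<\varepsilon a$ have total $\zeta$-mass above $1-\varepsilon$.*

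We use it in the following form.

**Lemma 6.** *For every $\varepsilon>0$ and integer $a\ge1$ there is $\xi>0$ with the following property for large $n$. If $\mu,\zeta$ are probability measures on $[0,1]$ with $H_n(\mu*\zeta)<H_n(\mu)+\xi n$, then at least $H_n(\zeta)-\varepsilon n$ levels $1\le j\le n$ satisfy $H_{j+a}(\mu)-H_j(\mu)\ge a-1$.*

## 3 The Expansion Game

A *window* is an interval $[y,y+\ell)$ with $y\in K_0+[-r,0]$ and $r/2<\ell\le r$. Windows lie in $K$, and finitely many of them cover $K$ except for its right endpoint.

Fix a round length $m\ge k$ with $Q=q^m\ge2$, and an initial window $[x_0,x_0+\ell_0)$. Let $\ell_i$ be the number of the form $2^{-j}\ell_0$ for which $r/2<Q^i\ell_i\le r$. Put
$$\delta_i=Q^i\ell_{i+1},\qquad\mathcal T_i=\{0,\delta_i,2\delta_i,\dots,(\ell_i/\ell_{i+1}-1)\delta_i\}.$$
Then $r/(2Q)<\delta_i\le r/Q$ and $\#\mathcal T_i<2Q$.

The initial position is $Y_0=x_0$. Each round $i=0,\dots,N-1$ has three steps.

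1. An *offset* $\theta_i$ is drawn uniformly from $[0,\delta_i)$, independently of the past. Let $\hat Y_i$ be $Y_i$ rounded up to the grid $\theta_i+\delta_i\mathbb Z$.
2. Despot's *shift* $t_i\in\mathcal T_i$ and People's word $w_i\in\{0,1\}^m$ are drawn. The pair must be *legal*, meaning that $w_i$ leads $Z_i=\hat Y_i+t_i$ into $K_0$.
3. The new position is $Y_{i+1}=T_{w_i}(Y_i+t_i)$.

The *record* $\mathcal F_i$ consists of the offsets and shifts before round $i$. It does not contain the words.

A *play* is a random process as above in which the law of $(t_i,w_i)$, given everything drawn earlier, depends only on $\mathcal F_i$, $\theta_i$ and $\hat Y_i$. So earlier words influence a move only through the rounded position. This is our counterpart of a positional strategy. The *payoff* is the conditional entropy $H(W\mid\mathcal F_N)$, where $W=w_0\dots w_{N-1}$.

Put $x_{i+1}=x_i+Q^{-i}t_i$. Sequences of shifts correspond bijectively to the *final intervals* $[x_N,x_N+\ell_N)$, and these partition the initial window.

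**Lemma 7.**

1. *The interval $[Y_i,Y_i+Q^i\ell_i)$ is a window. If $t$ is an independent uniform element of $\mathcal T_i$, then $\hat Y_i+t$ is uniform on this window, conditionally on the rounds before $i$.*
2. *Given $\mathcal F_N$, the word $W$ takes at most $M_{mN+k}(x)$ values, for every $x$ in the final interval.*

## 4 Escape Theorem

The *population* $\pi_i$ is the law of $Y_i$ given $\mathcal F_i$. It has finite support. A *$\sigma$-trap* is a union of at most $\sigma Q$ intervals of length $1/Q$. Let $e_\sigma(\pi)$ be the least mass that $\pi$ leaves outside a $\sigma$-trap.

**Theorem 8.** *Let $q$ be separated and $\eta>0$. There are $c,\sigma>0$, depending only on $q$ and $\eta$, with the following property. For every round length $m$ and all $N\ge N_0(q,\eta,m)$, each play with payoff at least $\eta mN$ satisfies*
$$\sum_{i<N}\mathbb E\,e_\sigma(\pi_i)\ge cN.$$

The proof uses the fact that the next few moves are almost independent of the fine details of the position. The random offsets were introduced for this purpose.

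**Lemma 9.** *Let $i+L\le N$, and let $C$ be the cell of level $j$ containing $Y_i$. One can construct a second continuation of the play from the record $\mathcal F_i$, called the shadow, with positions $\tilde Y_i,\dots,\tilde Y_{i+L}$, such that:*

1. *given $\mathcal F_i$ and $C$, the shadow is independent of $Y_i$ and has the same law as the true continuation;*
2. *with probability at least $1-(4/r)Q^L2^{-j}$, the two continuations have the same offsets, shifts and words.*

*On the latter event, $Y_{i+L}$ equals $Y^*=Q^L(Y_i-\tilde Y_i)+\tilde Y_{i+L}$.*

*Proof of Theorem 8.* Take $D$ from (2) and put $\gamma=\eta/(2D)$. Choose an integer $g\ge0$ with $(4/r)2^{-g}\le\gamma/24$, and set
$$\sigma=2^{-g-7},\qquad c=\gamma/25.$$
Suppose the conclusion fails for some $m$ along a sequence of plays with $N\to\infty$. Put $b=\lceil\log Q\rceil$.

In this proof, $\mathbb E$ and $\mathbb P$ include an average over $i<N$. Shifting $i$ by a constant, or omitting a bounded number of rounds, changes these averages by $o(1)$. Passing to a subsequence, we may assume that
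$$F(j)=\lim_{N\to\infty}\mathbb E\,H_j(\pi_i)$$
exists for every $j\ge0$. It satisfies $0\le F(j+1)-F(j)\le1$.

**Step 1: a convolution with little entropy gain.** Fix integers $L\ge2$ and $n\ge8$, and put
$$j_0=\lfloor L\log Q\rfloor-2,\qquad j_1=\lceil L\log Q+\log n\rceil.$$
Let $C$ be the cell of level $j_1$ containing $Y_i$, and take the shadow of Lemma 9. It disagrees with the true play with probability $O(1/n)$.

Put $G=\tilde Y_{i+L}-Q^L\tilde Y_i$, and condition on $C$ and on the shadow's record at round $i+L$. Then $Y_i$ and $G$ are independent, $Y_i$ has law $\pi_i|C$, and $G$ ranges over an interval of length at most $3$.

Let $\mu$ be the conditional law of the fractional part of $2^{j_0}Y_i$. Let $\zeta$ be the conditional law of $2^{j_0}Q^{-L}G$, translated into $[0,1]$. The conditional law of $Y^*=Q^LY_i+G$ is an affine image of $\mu*\zeta$ with slope between $4$ and $8$. By concavity and (3),
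$$\mathbb E\,H_n(\mu*\zeta)\le\mathbb E\,H_n(\pi_{i+L})+O(1).$$
We also have $\mathbb E\,H_n(\mu)=\mathbb E\,H_{j_0+n}(\pi_i)-\mathbb E\,H_{j_1}(\pi_i)$. Therefore
$$\limsup_{N\to\infty}\mathbb E\big[H_n(\mu*\zeta)-H_n(\mu)\big]\le F(j_0)+F(n)-F(j_0+n)+O(\log n).\tag{4}$$

The left side is at least $-O(1)$. As $L$ varies, consecutive values of $j_0$ differ by at most $b$. Thus
$$F(j+n)\le F(j)+F(n)+O(b+\log n)\quad\text{for all }j.$$
Iteration gives $\limsup_jF(j)/j\le(F(n)+O(b+\log n))/n$ for every $n\ge8$. Hence $F(j)/j$ converges.

From now on take $n=2DmL$. The right side of (4) is then $o(n)$ as $L\to\infty$.

**Step 2: many uniform levels.** Take $L=\lfloor n'/m\rfloor$, where $n'$ is a large length at which (2) holds. Given the shadow's record, $G$ is a constant minus $P_w$, where $w$ is the shadow's word of length $mL$. By (2), distinct words give atoms of $\zeta$ in distinct cells of level $n$. So $H_n(\zeta)$ is the conditional entropy of that word.

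The shadow has the law of the true play, and $C$ is determined by the earlier words and the record. Hence, for each $i$, the mean of $H_n(\zeta)$ is at least
$$H(w_i\dots w_{i+L-1}\mid w_0\dots w_{i-1},\mathcal F_N).$$
Average over $i$ and use the chain rule. The assumption on the payoff gives
$$\mathbb E\,H_n(\zeta)\ge\eta mL-o(1)=\gamma n-o(1).$$

Apply Lemma 6 with $a=2b$ and $\varepsilon=\gamma/4$. By (4) and Markov's inequality, its hypothesis holds with probability tending to $1$ when first $N$ and then $L$ tends to infinity. Call a level $j\in[j_1,j_0+n]$ *good* if
$$H_{j+2b}(\pi_i|C)-H_j(\pi_i|C)\ge2b-1.$$
Since $j_1-j_0=O(\log n)$, we can fix a large $L$ for which the expected number of good levels is at least $\gamma n/2$ for all large $N$.

Put $\lambda(L')=\lceil L'\log Q\rceil+g$. For every good $j$ there is $L'\ge1$ with $j\le\lambda(L')<j+b$. Each level contributes at most one bit, so this $L'$ satisfies
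$$H_{\lambda(L')+b}(\pi_i|C)-H_{\lambda(L')}(\pi_i|C)\ge b-1.\tag{5}$$
Each $L'$ arises from at most $b$ levels, and at most $3n/b$ values of $L'$ can arise. So some $L'$ with $\lambda(L')\ge j_1$ satisfies (5) with probability at least $\gamma/6$. This $L'$ is bounded independently of $N$.

**Step 3: escape.** Apply Lemma 9 again, with $L'$ rounds and the cell $C'\subseteq C$ of level $\lambda(L')$ containing $Y_i$. The new shadow disagrees with the true play with probability at most $\gamma/24$.

Let $B$ be an optimal $\sigma$-trap for $\pi_{i+L'}$. It is a function of the record. Let $\tilde B$ be the same function of the shadow's record.

Condition on $\mathcal F_i$, $C'$ and the whole shadow. Then $Y_i$ has law $\pi_i|C'$. The event $Y^*\in\tilde B$ confines $Y_i$ to at most $\sigma Q$ intervals of length $Q^{-L'-1}$. These meet at most $2^{g+3}\sigma Q\le2^{b-4}$ of the $2^b$ subcells of $C'$ of level $\lambda(L')+b$.

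A distribution on $2^b$ points with entropy $b-\Delta$ gives mass at most $(1+\Delta)/4$ to any set of at most $2^{b-4}$ points. When (5) holds, the mean of $\Delta$ over the cells $C'\subseteq C$ is at most $1$. In that case $Y^*\notin\tilde B$ with conditional probability at least $1/2$. We conclude that
$$\mathbb E\,e_\sigma(\pi_{i+L'})=\mathbb P(Y_{i+L'}\notin B)\ge\frac\gamma{12}-\frac\gamma{24}-o(1).$$
This contradicts the assumption that $\mathbb E\,e_\sigma(\pi_i)<\gamma/25$. ∎

## 5 Solving the Game

Throughout this section $q$ is separated.

### 5.1 Typical Points

Let $\beta_m$ be the infimum, over all windows, of the mean of $f_m$ on the window. A bound that holds for one round at every position extends to long plays.

**Lemma 10.** *For every round length $m$ and every $\varepsilon>0$, the measure of $\{y\in K:f_n(y)<(\beta_m/m-\varepsilon)n\}$ decays exponentially in $n$.*

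We will improve this bound by letting some positions choose freely among all legal pairs.

**Lemma 11.** *There is $c_1\in(0,1]$, depending only on $q$, such that for large $m$ there are at least $c_12^m$ legal pairs in every round.*

**Theorem 12.** *For every $\varepsilon>0$, the measure of $\{y\in K:f_n(y)<(\Lambda-\varepsilon)n\}$ decays exponentially in $n$.*

*Proof.* Put $\beta=\sup_m\beta_m/m$. By Lemma 1(3), $\beta>0$. By Lemma 10 it suffices to show that $\beta\ge\Lambda$, so suppose that $\beta<\Lambda$.

Take $c,\sigma$ from Theorem 8 with $\eta=\beta/2$. Put $\kappa=\sigma c_1r/12$, and fix
$$0<\varepsilon<\tfrac14\min\{\beta,\ \kappa c(\Lambda-\beta)\}.$$
Let $E_m=\{y\in K:f_m(y)<(\beta-\varepsilon)m\}$. By Lemma 10, $|E_m|\to0$.

For large $m$ and an arbitrary initial window, we define a play round by round. Given $\mathcal F_i$ and $\theta_i$, call a grid point *light* if $\hat Y_i$ equals it with probability at most $1/(\sigma Q)$. If $\hat Y_i$ is light, then with probability $\kappa$ the round is declared *free*. In a free round, $(t_i,w_i)$ is uniform among all legal pairs.

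Let $\omega(t)$ be the probability, given $\mathcal F_i$ and $\theta_i$, that the round is free and $t_i=t$. For fixed $t$, each word is legal for at most $3/r$ grid points. Lemma 11 therefore gives
$$\omega(t)\le\frac{\kappa}{\sigma Q}\cdot\frac{3\cdot2^m/r}{c_12^m}=\frac1{4Q}\le\frac1{2\,\#\mathcal T_i}.$$
In a round that is not free, draw $t_i$ with probabilities proportional to $1/\#\mathcal T_i-\omega(t)$. These probabilities are at most $2/\#\mathcal T_i$. Then draw a legal word uniformly.

By construction, each shift is exactly uniform given the record and the current offset. So a uniform point $x$ of the final interval is uniform on the initial window.

We now estimate the payoff. In a free round, the pair $(t_i,w_i)$ has entropy at least $\log\#\mathcal T_i+\Lambda m-O(1)$. In any other round, it has entropy at least $\log\#\mathcal T_i-1$ plus the conditional mean of $f_m(Z_i)$. By Lemma 7(1), the probability that the round is not free and $Z_i\in E_m$ is at most $4|E_m|/r$.

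Add these estimates using concavity and the chain rule, and subtract the entropy $\sum\log\#\mathcal T_i$ of the shifts. For large $m$ this gives
$$H(W\mid\mathcal F_N)\ge(\beta-2\varepsilon)mN+(\Lambda-\beta)m\sum_{i<N}\mathbb P(\text{round }i\text{ is free}).\tag{6}$$

In particular the payoff is at least $\beta mN/2$, so Theorem 8 applies for large $N$. There are fewer than $\sigma Q$ grid points that are not light, so the positions that round to them lie in a $\sigma$-trap. Since $\theta_i$ is independent of $(\mathcal F_i,Y_i)$, the sum in (6) is at least $\kappa cN$. The payoff is thus at least $(\beta+2\varepsilon)mN$.

By Lemma 7(2), the payoff is at most $\mathbb Ef_{mN+k}(x)$. The initial window was arbitrary, and $N_0$ does not depend on it. Hence $\beta_{mN+k}\ge(\beta+2\varepsilon)mN$ for large $N$, which contradicts the definition of $\beta$. ∎

### 5.2 Negative Moments

Despot may now choose an atypical point, at a cost equal to the information needed to specify it.

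**Theorem 13.** *Let $s>0$ and $\Psi_n=\int_KM_n(y)^{-s}\,dy$ for $n\ge k$. Put $V=\liminf\big(-\frac1n\log\Psi_n\big)$. Then*
$$V\ge\min\{s\Lambda,\ \log q-h\}.$$
*If $q<\varphi$, then $V\ge s\Lambda$.*

*Proof.* Suppose the assertion fails. Then $\Delta=(s\Lambda-V)/2$ is positive. By Lemma 3 there is $\eta>0$ such that, for large $n$,
$$\big|\{x\in K_0:f_n(x)\le\eta n\}\big|\le2^{-(V+\eta)n}.\tag{7}$$
Take $c,\sigma$ from Theorem 8 for $\eta/2$, and fix
$$0<\varepsilon<\min\{\eta/2,\ s\eta/20,\ c\Delta/12\}.$$

**A one-round inequality.** Let $E_m=\{y\in K:sf_m(y)<(V+\Delta)m\}$. By Theorem 12, $|E_m|\to0$. On $K$ define
$$\psi=-sf_m+\Delta m\,\mathbf 1_{K\setminus E_m}.$$
Outside $E_m$ we have $\psi\le-Vm$. Hence, for large $m$,
$$\frac2r\int_K2^\psi\le\frac2r\big(\Psi_m+|K|\,2^{-Vm}\big)\le2^{-(V-2\varepsilon)m}.\tag{8}$$
Fix such an $m$, large enough that also $2|E_m|/(r\sigma)\le c/2$.

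**Despot's strategy.** Every point of $K$ is led into $K_0$ by a word of length $k$, so $\Psi_{n+k}\le2^k\int_{K_0}M_n^{-s}$. Split $K_0$ according to a finite cover by windows and the integer part of $f_n$. For infinitely many $n$ we obtain an integer $a\ge0$ and a set $X\subseteq K_0$, contained in one window, such that
$$a\le f_n<a+1\ \text{ on }X,\qquad sa+d\le(V+2\varepsilon)n,\quad\text{where }d=-\log|X|.\tag{9}$$
The set $X$ has larger measure than the set in (7), so $a+1>\eta n$.

Put $N=\lfloor(n-k)/m\rfloor$. Despot draws $x$ uniformly from $X$ and plays the shifts whose final interval contains $x$. People always chooses a legal word uniformly. This is a play, because $x$ is independent of People's earlier choices given the record. Its payoff is
$$\mathcal H=\sum_{i<N}\mathbb Ef_m(Z_i),$$
and $\mathcal H\le a+1$ by Lemma 7(2).

Each final interval has probability at most $\ell_N/|X|$. Hence the entropy deficits $d_i=\log\#\mathcal T_i-H(t_i\mid\mathcal F_i)$ have sum at most $d$.

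Recall the Gibbs inequality $\mathbb E_P\psi\le D_{\rm KL}(P\|P_0)+\log\mathbb E_{P_0}2^\psi$. Apply it to the conditional law $P$ of $(\theta_i,t_i)$ given the earlier rounds, with $P_0$ uniform. By Lemma 7(1) and (8),
$$\mathbb E\,\psi(Z_i)\le d_i-(V-2\varepsilon)m.$$
Sum over $i$ and use (9). For large $n$ we get
$$s(a-\mathcal H)+\Delta m\sum_{i<N}\mathbb P(Z_i\notin E_m)\le5\varepsilon n.$$
Since $a+1>\eta n$ and $\mathcal H\le a+1$, it follows that
$$\mathcal H\ge\frac\eta2mN,\qquad\sum_{i<N}\mathbb P(Z_i\notin E_m)\le\frac{6\varepsilon}\Delta N<\frac c2N.\tag{10}$$

**The contradiction.** Given $t_i$, the expected number of grid points $y$ with $y+t_i\in E_m$ is at most $2Q|E_m|/r$. By Markov's inequality, this number exceeds $\sigma Q$ with probability at most $c/2$. When it does not, the positions $Y_i$ that give $Z_i\in E_m$ lie in a $\sigma$-trap.

The pair $(\theta_i,t_i)$ is independent of $Y_i$ given $\mathcal F_i$. Therefore
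$$\mathbb P(Z_i\notin E_m)\ge\mathbb E\,e_\sigma(\pi_i)-c/2.$$
By the first inequality in (10) and Theorem 8, these probabilities have sum at least $cN/2$. This contradicts the second inequality in (10). ∎

### 5.3 The Spectrum and the Local Dimensions

By Lemma 1(2), every $x\in K_0$ satisfies
$$M_{n+k}(x)^{-s}\le\frac{q^n}{2r}\int_{B(x,rq^{-n})}M_n(y)^{-s}\,dy.\tag{11}$$

**Theorem 14.** *For every separated $q\in(1,2)$ and every real $p$, the limit $\tau(p)$ exists and*
$$\tau(p)=\min\Big\{p-1,\ \frac p{\log q}-\dim_HU_q\Big\}.$$

*Proof.* For $p\ge0$ the right side equals $p-1$. Every packing has $O(1/\rho)$ balls, and some packing carries mass bounded away from zero. By Theorem 4, each ball has mass at most $\rho^{1-o(1)}$. Together with Jensen's inequality, these facts give $\tau(p)=p-1$.

Now let $p=-s<0$, and put $\Theta=\max\{(1+s)\log q,\ s+h\}$. By Lemma 2, we must show that $\Sigma_{-s}(\rho)=2^{\Theta n+o(n)}$ when $\rho$ is comparable to $q^{-n}$.

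**Upper bound.** Take the least $n$ with $Rq^{-n}\le\rho$. The centers of a packing are at least $2Rq^{-n}$ apart. For any such points $x_j$ in $K_0$, the balls in (11), taken with $n-k$ in place of $n$, have bounded overlap. Theorem 13 then gives
$$\sum_j\big(2^{-n}M_n(x_j)\big)^{-s}\le O\big(2^{sn}q^n\Psi_{n-k}\big)\le2^{\Theta n+o(n)}.\tag{12}$$
By (1), this bounds the contribution of the centers in $K_0$.

Next consider the centers that first enter $K_0$ after $i<n$ steps of the midpoint rule. They do so by the word $0^i$ or $1^i$. Applying (12) to their images, with $n-i$ in place of $n$, bounds their contribution by $2^{si+\Theta(n-i)+o(n)}$.

Only $O(1)$ centers remain, and they contribute $O(2^{sn})$. Since $s\le\Theta$, the upper bound follows.

**Lower bound.** A packing with a number of balls comparable to $1/\rho$ gives $\Sigma_{-s}(\rho)\ge\text{const}\cdot\rho^{-1-s}$, by convexity.

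For the other term, put $c_2=\frac13\min\{1,|S|\}$ and take the largest $n$ with $\rho\le c_2q^{-n}$. For each forced word $w$ of length $n$, choose a point $x_w$ that produces it while avoiding $S$. These points are at least $|S|q^{-n}$ apart, so the balls $B(x_w,\rho)$ are disjoint.

If the cylinder of $w'$ meets $B(x_w,\rho)$, then $T_{w'}x_w$ is within $c_2$ of $I$. At the first digit where $w'$ differs from $w$, the position becomes at most $0$ or at least $R$. After that, only a constant run of digits can keep it within $c_2$ of $I$. So there are at most $n+1$ such words $w'$, and
$$\nu(B(x_w,\rho))\le(n+1)2^{-n}.$$
Hence $\Sigma_{-s}(\rho)\ge u_n2^{sn}(n+1)^{-s}=2^{(s+h)n+o(n)}$. ∎

**Theorem 15.** *Let $q\in(1,2)$ be separated. For Lebesgue almost every $x\in I$,*
$$\lim_{n\to\infty}N_n(x)^{1/n}=\frac2q,\qquad\lim_{\rho\to0}\frac{\log\nu(B(x,\rho))}{\log\rho}=1.$$
*If $q<\varphi$, both limits hold for every $x\in(0,R)$, uniformly on compact subsets. The same is true with $M_n$ in place of $N_n$.*

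*Proof.* Theorem 4 and (1) give the upper bounds on $\nu(B(x,\rho))$ and on $N_n(x)$ at all points. By (1), it remains to prove that $f_n(x)\ge\Lambda n-o(n)$. By Lemma 1(1), it suffices to do so on $K_0$.

For almost every $x$, this follows from Theorem 12 and the Borel–Cantelli lemma. If $q<\varphi$, then (11) and Theorem 13 give, for every $s>0$,
$$\min_{K_0}f_{n+k}\ge\Big(\Lambda-\frac{\log q}s\Big)n-o(n).$$
Letting $s\to\infty$ completes the proof. ∎

For $q>\varphi$, the interior point $1/(q^2-1)$ has the unique expansion $0101\dots$. So the statement for every point fails above $\varphi$.

## 6 Related Models

### 6.1 Finite Entropy Games

Partition $I$ into finitely many intervals of positive length at most $\varepsilon$. A point $y$ of the $i$-th interval defines a row, whose $j$-th entry counts the digits that lead $y$ into the $j$-th interval. Choosing one row independently for each $i$ gives a finite set of matrices $\mathcal A$ with independent row uncertainty.

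By [1], the least spectral radius in $\mathcal A$ is the value of the corresponding game with a trivial maximizing player. In this game Despot may displace the position at every step, separately on each branch. Small displacements turn out to gain him little.

**Corollary 16.** *If $q<\varphi$ is separated, this value tends to $2/q$ as $\varepsilon\to0$.*

*Proof.* Averaging each row over $y$ gives a matrix in the convex hull of $\mathcal A$. The vector of interval lengths is a positive left eigenvector of this matrix, with eigenvalue $2/q$. The least spectral radius is the same over $\mathcal A$ and over its convex hull [15, Corollary 1]. So the value is at most $2/q$.

Conversely, fix $m$. Let $v$ be the indicator vector of the intervals that meet $K_0+[-r/2,r/2]$. A word of length $m$ leading a point of $K$ into $K_0$ keeps it at distance at least $rq^{-m}$ from the ends of $I$. For small $\varepsilon$, the same digits can therefore be followed in the graph of any $A\in\mathcal A$, with final error below $r/2$. Hence
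$$A^mv\ge\big(\min_KM_m\big)v.$$
The spectral radius of $A$ is thus at least $(\min_KM_m)^{1/m}$, which tends to $2/q$ by Theorem 15. ∎

### 6.2 Normal Expansions

An expansion is *normal* if every word of length $j$ occurs in it with frequency $2^{-j}$. For $q$ close to $1$, Erdős and Komornik [6] showed that every interior point has an expansion containing all finite words. Baker and Kong [2] studied expansions with equal frequencies of the two digits. For the bases considered here, we obtain full normality.

**Corollary 17.** *If $q<\varphi$ is separated, every $x\in(0,R)$ has a normal expansion.*

*Proof.* Fix $\varepsilon\in(0,1)$. Call a block of length $\ell$ *bad* if some word of length $j\le1/\varepsilon$ occurs in it with a frequency differing from $2^{-j}$ by more than $\varepsilon$. Choose $\ell\ge\varepsilon^{-2}$ so large that bad blocks have proportion at most $\varepsilon/2$ and $2^{1-\ell}\le q^{-\ell}$.

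Give bad blocks twice the probability of the others. A word of $N$ blocks, at least $\varepsilon N$ of them bad, then has probability at least
$$2^{-\ell N}\Big(\frac{2^\varepsilon}{1+\varepsilon/2}\Big)^N,$$
and the fraction exceeds $1$. By Theorem 4, the number of such words leading a given point into $I$ is exponentially smaller than $2^{\Lambda\ell N}$, uniformly in the point.

By Theorem 15, there is therefore an $N$ such that every point of $K_0$ is led into $K_0$ by a word of $N$ blocks with fewer than $\varepsilon N$ bad ones. Lead $x$ into $K_0$ and concatenate such words, letting $\varepsilon$ decrease to zero slowly enough. The resulting expansion is normal. ∎

## 7 Conclusions

For separated bases, the spectrum of the Bernoulli convolution has exactly one corner, at $p=-(\log q-h)/\Lambda$. To its right the spectrum is that of Lebesgue measure. To its left it is determined by the numbers with a unique expansion. Below the golden ratio, only the two endpoints have an exceptional local dimension.

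Several questions remain. For $q>\varphi$, the spectrum does not tell us which local dimensions strictly between $1$ and $1/\log q$ occur. Our estimates allow subexponential errors, so they do not give continuity or positivity of a density. Finally, we have not treated biased digits or bases that are not separated. By [7], Theorem 15 fails for Pisot bases.

## References

1. E. Asarin, J. Cervelle, A. Degorre, C. Dima, F. Horn and V. Kozyakin. Entropy games and matrix multiplication games. In *Proc. STACS*, 2016.
2. S. Baker and D. Kong. Numbers with simply normal β-expansions. *Math. Proc. Cambridge Philos. Soc.* 167, 2019.
3. J. Barral and D.-J. Feng. On multifractal formalism for self-similar measures with overlaps. *Math. Z.* 298, 2021.
4. K. Dajani and C. Kraaikamp. Random β-expansions. *Ergodic Theory Dynam. Systems* 23, 2003.
5. P. Erdős, I. Joó and V. Komornik. Characterization of the unique expansions $1=\sum q^{-n_i}$ and related problems. *Bull. Soc. Math. France* 118, 1990.
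6. P. Erdős and V. Komornik. Developments in non-integer bases. *Acta Math. Hungar.* 79, 1998.
7. D.-J. Feng and N. Sidorov. Growth rate for beta-expansions. *Monatsh. Math.* 162, 2011.
8. H. Furstenberg. Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation. *Math. Systems Theory* 1, 1967.
9. M. Hochman. On self-similar sets with overlaps and inverse theorems for entropy. *Ann. of Math.* 180, 2014.
10. T. Jordan and A. Rapaport. Dimension of ergodic measures projected onto self-similar sets with overlaps. *Proc. London Math. Soc.* 122, 2021.
11. T. Jordan, P. Shmerkin and B. Solomyak. Multifractal structure of Bernoulli convolutions. *Math. Proc. Cambridge Philos. Soc.* 151, 2011.
12. T. Kempton. Counting β-expansions and the absolute continuity of Bernoulli convolutions. *Monatsh. Math.* 171, 2013.
13. V. Komornik, D. Kong and W. Li. Hausdorff dimension of univoque sets and Devil's staircase. *Adv. Math.* 305, 2017.
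14. R. D. Mauldin and K. Simon. The equivalence of some Bernoulli convolutions to Lebesgue measure. *Proc. Amer. Math. Soc.* 126, 1998.
15. Yu. Nesterov and V. Yu. Protasov. Optimizing the spectral radius. *SIAM J. Matrix Anal. Appl.* 34, 2013.
16. P. Shmerkin. On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions. *Ann. of Math.* 189, 2019.
17. B. Solomyak. On the random series $\sum\pm\lambda^n$ (an Erdős problem). *Ann. of Math.* 142, 1995.

## Appendix A: Proofs

**Proof of Lemma 1.** (1) If $0<x\le R/2$, then $x<qx\le(R+1)/2$. So such a point stays in $K_0$ if it is already there, and otherwise grows geometrically until it enters $K_0$. The other half of the interval is symmetric under $x\mapsto R-x$.

(2) A word of length $n$ that leads $y$ into $K_0$ leads $x$ into $K$. It can be extended by $k$ digits so as to lead $x$ into $K_0$.

(3) Under the midpoint rule an interval expands by the factor $q$ until its image contains $R/2\in S$. So two distinct words of equal length lead some compact subinterval into $(0,R)$. Now apply part (1). ∎

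**Proof of Lemma 2.** Let $U'$ be the compact set of points whose midpoint orbit avoids $S$. A point has a unique expansion exactly when its orbit avoids the closure of $S$. Hence $U_q\subseteq U'$, and $U'\setminus U_q$ is countable.

The digit sequences of $U'$ form a subshift. Two points whose sequences share exactly $j$ initial digits are at distance between $|S|q^{-j}$ and $Rq^{-j}$. By Furstenberg's formula [8, Proposition III.1], $\dim_HU'$ is the entropy of this subshift divided by $\log q$.

Every word of the subshift is forced. Conversely, by compactness, for each $\ell$ there is $\ell'$ such that the first $\ell$ digits of any forced word of length $\ell'$ occur in the subshift. Subwords of forced words are forced, so the entropy equals $h$. ∎

**Proof of Lemma 3.** Fix $\ell\ge3/\varepsilon$ with $u_\ell\le2^{(h+\varepsilon/3)\ell}$. There is a compact $S'\subset S$ with the following property: if the midpoint word of length $\ell$ from $y\in K_0$ is not forced, then one of its first $\ell$ positions lies in $S'$. Otherwise, a limit of points producing one and the same non-forced word would show that this word is forced.

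By Lemma 1(1), there is then an integer $a$ such that every such $y$ is led into $K_0$ by two distinct words of length $a\ell$.

Grow a tree from $x\in K_0$ as follows. At a position whose midpoint word of length $\ell$ is forced, follow that word. At any other position, branch into the two words just found. Stop when the length exceeds $n-a\ell$.

The leaves extend to distinct words counted by $M_n(x)$. If $f_n(x)\le\eta n$, some leaf therefore has at most $\eta n$ branchings above it. So $x$ is led into $K_0$ by a word of length $n$ in which all but $a\eta n+a+1$ of the consecutive blocks of length $\ell$ are forced. The number of such words is at most
$$2^{n/\ell+1}\,u_\ell^{\,n/\ell}\,2^{\ell(a\eta n+a+1)}.$$
Each accounts for an interval of length $q^{-n}$. Taking $\eta=\varepsilon/(4a\ell)$ gives the bound.

If $q<\varphi$, then $(1/q,1]\subset S$. Every $x\in(0,1/q]$ reaches this interval by repeated multiplication by $q$. By symmetry, every interior point reaches $S$. So each point of $K_0$ is led into $(0,R)$ by two distinct words of equal length.

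This condition is open. Compactness and Lemma 1(1) therefore give $k'$ with $M_{k'}\ge2$ on $K_0$. Hence $f_n\ge\lfloor n/k'\rfloor$ on $K_0$. ∎

**Proof of Lemma 6.** Apply Theorem 5 with $\varepsilon'=\min\{\varepsilon/4,1/(2a)\}$. A level of the first type satisfies
$$H_{j+a}(\mu)-H_j(\mu)\ge(1-\varepsilon')^2a\ge a-1.$$
A level of the second type satisfies $H_{j+a}(\zeta)-H_j(\zeta)\le2\varepsilon'a$. If $A$ levels are of the first type, then
$$H_n(\zeta)\le\frac1a\sum_{j=1}^n\big(H_{j+a}(\zeta)-H_j(\zeta)\big)+O(a)\le A+3\varepsilon'n+O(a).$$
For large $n$ this gives $A\ge H_n(\zeta)-\varepsilon n$. ∎

**Proof of Lemma 7.** (1) We have $Y_{i+1}=T_{w_i}Z_i-Q(\hat Y_i-Y_i)\in K_0+[-r,0]$, so the interval is a window. Given the earlier rounds, $\hat Y_i$ is uniform on $[Y_i,Y_i+\delta_i)$. The translates of this interval by $\mathcal T_i$ tile the window.

(2) By induction, $Y_i=T_{w_0\dots w_{i-1}}x_i$. So every possible $W$ leads the whole final interval into a window, and hence into $K$. Each such word extends by $k$ digits to a word counted by $M_{mN+k}(x)$. ∎

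**Proof of Lemma 9.** Draw $\tilde Y_i$ from $\pi_i|C$, conditionally independently of $Y_i$. Run the rules of the play from both points, using the same fresh offsets and the same fresh random seeds. This gives property (1).

The moves agree as long as the rounded positions agree. After $a$ agreeing rounds, the two positions are at distance at most $Q^a2^{-j}$. The next random grid separates them with probability at most $(2Q/r)Q^a2^{-j}$. Summing over $a<L$ and using $Q\ge2$ gives property (2). ∎

**Proof of Lemma 10.** Let the shifts be independent and uniform, and let People choose legal words uniformly. Let $x$ be uniform on the final interval, so that it is uniform on the initial window.

By Lemma 7(1), each variable $f_m(Z_i)\in[0,m]$ has conditional mean at least $\beta_m$. By Azuma's inequality, the event
$$\sum_{i<N}f_m(Z_i)\ge(\beta_m-\varepsilon/3)N$$
fails with exponentially small probability.

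Given $\mathcal F_N$ and $x$, each value of $W$ has probability $2^{-\sum f_m(Z_i)}$. If $f_{mN+k}(x)\le(\beta_m-2\varepsilon/3)N$, then by Lemma 7(2) the event above has conditional probability at most $2^{-\varepsilon N/3}$. Such $x$ therefore form an exponentially small part of the window. Monotonicity of $f_n$ in $n$ and a finite cover of $K$ by windows complete the proof. ∎

**Proof of Lemma 11.** The points $\hat Y_i+t$ with $t\in\mathcal T_i$ are exactly the grid points in the current window. The set of points that a word $w$ leads into $K_0$ is an interval of length $1/Q\ge\delta_i$ inside the cylinder of $w$. So every word whose cylinder lies in the window belongs to a legal pair.

For large $m$, the proportion of such words is at least the $\nu$-measure of the middle half of the window. This measure is bounded below uniformly over all windows, because $\nu$ has support $I$. ∎
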